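\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bj}{\boldsymbol{j}}

\begin{document}

\title{Algebraic Independence of Hecke-Mahler Series\\ in an Arbitrary Complex Base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every complex number $\beta$ with $|\beta|>1$,
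algebraic or not, at least $k$ of the $k+1$ numbers $\beta$ and
$\sum_{n=0}^\infty f_i(\lfloor n\theta+\alpha\rfloor)\beta^{-n}$,
$1\le i\le k$, are algebraically independent. Here $\theta$ is any
irrational real number, $\alpha$ is any real number, and the $f_i$ are
polynomials with algebraic coefficients such that $1,f_1,\ldots,f_k$
are linearly independent. The bound is best possible.
\end{abstract}

\section{Introduction}

The subject of this paper is the Hecke-Mahler series
\begin{equation}
\xi(f):=\sum_{n=0}^\infty f(\lfloor n\theta+\alpha\rfloor)\,\beta^{-n},
\label{eq:HM}
\end{equation}
in which the slope $\theta$ is real and irrational, the intercept
$\alpha$ is real, $f$ is a polynomial with algebraic coefficients, and
the base $\beta$ is \emph{any} complex number with $|\beta|>1$. We
prove that
\begin{equation}
\trdeg_{\Q}\,\Q\bigl(\beta,\xi(f_1),\ldots,\xi(f_k)\bigr)\ \ge\ k
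\label{eq:main}
\end{equation}
whenever $1,f_1,\ldots,f_k$ are linearly independent
(Theorem~\ref{thm:main}). If $\beta$ is algebraic, this means that the
$\xi(f_i)$ are algebraically independent. If $\beta$ is transcendental
then $\xi(f_1)$ may well be algebraic, and it is so for a dense set of
bases. Thus~\eqref{eq:main} is sharp in both cases, and it says that
one such coincidence excludes any further one. In base $\beta=\pi$,
for instance, $\xi(f)$ is transcendental over $\Q(\pi)$ for every
non-constant $f$, with at most one exception up to replacing $f$ by
$af+b$. We obtain the same bound for the successive derivatives
of~\eqref{eq:HM} and, under a Diophantine hypothesis, for several
intercepts at once.

The case of~\eqref{eq:main} in which $\beta$ is algebraic, $k=1$, and
$f_1$ has integer coefficients is the main theorem of Luca, Ouaknine,
and Worrell~\cite{LOW24}, who use the $p$-adic Subspace Theorem. It was
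preceded by results for $\alpha=0$~\cite{Mahler,LP} and for linear
$f$~\cite{BL,LOW22}. Nguyen~\cite{Nguyen} has since generalised this
use of the Subspace Theorem and made it quantitative. Algebraic
independence at algebraic points has been studied by Mahler's method,
chiefly for quadratic $\theta$; see Nishioka~\cite{Nishioka},
Masser~\cite{Masser}, Tanaka and Tanuma~\cite{TT}, and Adamczewski and
Faverjon~\cite{AF}. Those works also allow several points at once,
which we do not. We know of no earlier result on~\eqref{eq:HM} that
holds for every complex base. The model for~\eqref{eq:main} is
Nesterenko's theorem on Eisenstein series~\cite{Nesterenko}. The closest
earlier results concern $k$ algebraically independent functions that
satisfy Mahler equations in one variable. For such functions, at a
transcendental point, Amou~\cite{Amou} obtained the lower bound
$\lfloor (k+1)/2\rfloor$ and Zorin~\cite[Section~2]{Zorin} the lower
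bound $k-1$. Both rely on the functional equations, which are not
available here.

To prove~\eqref{eq:main} we give two conditions on a sequence of
integer vectors, each of which yields the bound at every complex point.
Following~\cite{LOW24}, both conditions describe the \emph{defect} that
remains when a difference operator with a long step is applied to the
sequence. The first condition serves when $\theta$ is not a Liouville
number. It locates the defect so precisely that polynomials in its
generating series still have gaps. If~\eqref{eq:main} failed, we could
then construct a gap series that vanishes at $\beta^{-1}$ although its
first term dominates the others. The second condition serves when
$\theta$ is a Liouville number, and leads to a local argument with
rational approximants. The proofs use neither the Subspace Theorem nor
a criterion for algebraic independence. Several ingredients are
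classical: the pigeonhole construction of Thue and Siegel, the
dominant-term argument of Mahler's method, the use of resultants in
zero estimates~\cite{BM}, and Gelfond's principle that two integer
polynomials that are very small at the same point have a common
root~\cite{Gelfond}. Gaps in the powers of a sparse series were
exploited, in base $2$, in~\cite{BBCP}.

\section{Preliminaries}
\label{sec:prelim}

We write $A\ll B$ or $A=O(B)$ if $|A|\le cB$ for a constant $c$.
Constants may depend on the sequence and the point under consideration,
but not on the parameters of our constructions. The \emph{length}
$L(P)$ of a polynomial $P$ is the sum of the absolute values of its
coefficients; it is submultiplicative. For a tuple of variables
$Y=(Y_1,\ldots,Y_k)$ and a multi-index $\bj=(j_1,\ldots,j_k)$ we put
$Y^{\bj}:=\prod_iY_i^{j_i}$ and $|\bj|:=\sum_ij_i$, and $\deg_Y$ denotes
total degree in $Y$. The \emph{support} of a power series $\sum v_nz^n$
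is $\{n:v_n\ne0\}$. Its \emph{order}, written $\ord$, is the least
element of the support, or $\infty$ for the zero series.

Let $\|t\|$ denote the distance from $t\in\R$ to $\Z$. The convergents
$p_j/q_j$ of an irrational number $\theta$ satisfy
$p_jq_{j+1}-p_{j+1}q_j=\pm1$ and
\begin{equation}
\frac1{2q_{j+1}}<|q_j\theta-p_j|<\frac1{q_{j+1}},
\qquad
\|n\theta\|\ge|q_j\theta-p_j|\quad\text{for }0<n<q_{j+1}.
\label{eq:CF}
\end{equation}
The number $\theta$ is a \emph{Liouville number} if
$\limsup_j \log q_{j+1}/\log q_j=\infty$, and it is then transcendental.
If $\theta$ is not a Liouville number, then for every $N\ge2$ there is a
$j$ with $N\le q_j<q_{j+1}\le N^{O(1)}$, and $\|n\theta\|\ge N^{-O(1)}$
for $0<n\le N$.

Transcendence degree enters our first argument through the following
count.

\begin{proposition}
Let $\zeta,\xi_1,\ldots,\xi_k\in\mathbb C$ generate a field $\mathbb K$
of transcendence degree at most $t$ over $\Q$. Let $M\ge1$ and
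$D,h\ge M$ be integers. Then the polynomials $P\in\Z[z,Y]$ with
$\deg_zP\le D$, $\deg_YP\le M$, and $L(P)\le e^h$ take at most
$\exp(O(DhM^{t-1}))$ distinct values at $(\zeta,\xi_1,\ldots,\xi_k)$.
\label{prop:count}
\end{proposition}
\begin{proof}
We may assume that the transcendence degree equals $t$. Choose a
transcendence basis $\tau=(\tau_1,\ldots,\tau_t)$, with $\tau_1=\zeta$
if $\zeta$ is transcendental, and take coordinates with respect to a
basis of $\mathbb K$ over $\Q(\tau)$ that contains $1$. Choose a
non-zero $\Delta\in\Z[\tau]$ such that the matrices of multiplication by
$\Delta\zeta,\Delta\xi_1,\ldots,\Delta\xi_k$ have entries in $\Z[\tau]$.
If $\mu$ is a product of at most $s$ factors from
$\zeta,\xi_1,\ldots,\xi_k$, then the coordinates of $\Delta^s\mu$ lie in
$\Z[\tau]$ and have degree $O(s)$ and length $e^{O(s)}$. Write $v$ for
the value of $P$.

If $\zeta$ is transcendental, the coordinates of $\Delta^Mv$ lie in
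$\Z[\tau]$ and have degree $O(D)$ in $\tau_1$, degree $O(M)$ in the
other $\tau_i$, and length $e^{O(h)}$. So $v$ is determined by
$O(DM^{t-1})$ integers of size $e^{O(h)}$, as required.

Now let $\zeta$ be algebraic of degree $d$, and let $a$ be a positive
integer such that $a\zeta$ is an algebraic integer. For $n\le D$, the
number $a^D\zeta^n$ is a combination of $1,\zeta,\ldots,\zeta^{d-1}$
with integer coefficients of size $e^{O(D)}$. Hence the coordinates of
$a^D\Delta^{M+d}v$ lie in $\Z[\tau]$ and have degree $O(M)$ and length
$e^{O(h+D)}$. This leaves $\exp(O(M^t(h+D)))$ possibilities for $v$,
and $M(h+D)\le2Dh$.
\end{proof}

Our second argument uses a standard form of Liouville's inequality.

\begin{proposition}
Let $A,B\in\Z[z]$ have degree at most $D$, with $A\ne0$. If
$A(\gamma)=0$ and $B(\gamma)\ne0$, then $|B(\gamma)|\ge(L(A)L(B))^{-D}$.
\label{prop:liouville}
\end{proposition}
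\begin{proof}
Let $a\prod_{j=1}^d(z-\gamma_j)$ be the minimal polynomial of $\gamma$
over $\Z$. It divides $A$ in $\Z[z]$, so $d\le D$ and its Mahler measure
$|a|\prod_j\max(1,|\gamma_j|)$ is at most $L(A)$. The non-zero integer
$a^D\prod_jB(\gamma_j)$ therefore has absolute value at most
$|B(\gamma)|L(B)^{d-1}L(A)^D$.
\end{proof}

\section{Two Independence Conditions}
\label{sec:conditions}

Throughout this section $\bu=\langle u_n\rangle_{n=0}^\infty$ is a
sequence of vectors $u_n=(u_{n,1},\ldots,u_{n,k})\in\Z^k$ such that
$|u_{n,i}|\le(n+2)^{c_1}$ for some constant $c_1\ge0$. We put
$F_i(z):=\sum_{n\ge0}u_{n,i}z^n$ and $F:=(F_1,\ldots,F_k)$. Given
positive integers $\sigma$ and $r$, the \emph{defect} of $\bu$ with step
$r$ is the sequence of vectors
\[
w_n=(w_{n,1},\ldots,w_{n,k}):=\sum_{l=0}^\sigma b_l\,u_{n-lr}
\quad(n\ge\sigma r),
\qquad\text{where } b_l:=(-1)^l\binom{\sigma}{l}.
\]
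Thus $w_n$ is the coefficient of $z^n$ in $(1-z^r)^\sigma F(z)$. The
step will always be clear from the context.

\begin{example}
Let $k=1$, $u_n=\lfloor n\sqrt2\rfloor$, $\sigma=2$, and $r=12$. The
generating series of the defect is
\[ G(z)=z^{24}-z^{41}+z^{53}-z^{70}+z^{82}-z^{111}+\cdots . \]
For every $n$ in its support, $n\sqrt2$ lies in $[-0.06,0]$ modulo $1$.
Unlike mere sparseness, this property behaves well under multiplication.
For $n$ in the support of
\[ G(z)^2=z^{48}-2z^{65}+2z^{77}+z^{82}-4z^{94}+\cdots \]
the number $n\sqrt2$ lies in $[-0.12,0]$ modulo $1$. Since
$\|m\sqrt2\|>0.12$ for $1\le m\le4$, any two exponents of $G^2$,
however large, differ by at least $5$.
\end{example}

Our first condition combines this property with a quantitative form of
linear independence.

\begin{definition}
The sequence $\bu$ satisfies \emph{Condition} (A) if there are an
irrational real $\theta$ that is not a Liouville number, real numbers
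$\alpha_1,\ldots,\alpha_k$, and positive integers $\sigma,C$ such that
the following hold for every integer $N\ge2$.
\begin{enumerate}
\item \emph{Thin Defect}: there is a step $r$ with $N\le r\le N^C$ for
which $w_{n,i}\ne0$ implies $\|n\theta+\alpha_i\|\le1/N$.
\item \emph{Short Runs}: if $A_1,\ldots,A_k\in\Q[z]$ have degree at
most $N$ and are not all zero, then the support of $\sum_iA_iF_i$ meets
$[n,n+N^C]$ for every integer $n\ge N$.
\end{enumerate}
\label{def:A}
\end{definition}

\begin{theorem}
If $\bu$ satisfies Condition (A), then
$\trdeg_\Q\Q(\zeta,F_1(\zeta),\ldots,F_k(\zeta))\ge k$ for every
$\zeta\in\mathbb C$ with $0<|\zeta|<1$.
\label{thm:A}
\end{theorem}
\begin{proof}
We first fix some notation that depends on an integer $N\ge2$. Let $r$
be given by the Thin-Defect Property, put $Q:=(1-z^r)^\sigma$, and write
\[ QF_i=R_i+G_i, \]
where $R_i\in\Z[z]$ comprises the terms of degree less than $\sigma r$.
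Put $R:=(R_1,\ldots,R_k)$ and $G:=(G_1,\ldots,G_k)$. For a polynomial
$E\in\Q[z,X]$, where $X=(X_1,\ldots,X_k)$, define
\[ E^*(z,Y):=E(z,QY-R), \qquad\text{so that}\qquad E^*(z,F)=E(z,G). \]
The map $E\mapsto E^*$ is linear and injective, and we have
$\deg_YE^*=\deg_XE$ and $\deg_zE^*\le\deg_zE+\sigma r\deg_XE$.

Define the \emph{phase} of the monomial $z^nX^{\bj}$ to be
$n\theta-\sum_ij_i\alpha_i\in\R/\Z$. By the Thin-Defect Property,
\begin{equation}
\Bigl\|m\theta-\Bigl(n\theta-\sum_ij_i\alpha_i\Bigr)\Bigr\|\le\frac{|\bj|}{N}
\quad\text{for all $m$ in the support of $z^nG^{\bj}$.}
\label{eq:phase}
\end{equation}
Say that $E$ has \emph{width at most} $\eta$ if the phases of its
monomials lie in an arc of $\R/\Z$ of length $\eta$. In that case
\eqref{eq:phase} gives
\begin{equation}
\|(m-m')\theta\|\le\eta+\frac{2\deg_XE}{N}
\quad\text{for all $m,m'$ in the support of $E(z,G)$.}
\label{eq:width}
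\end{equation}

We use the following zero estimate, whose proof is postponed.
\begin{claim}
There is a constant $c_2$ such that $\ord P(z,F)\le D^{c_2}$ for every
integer $D\ge2$ and every non-zero $P\in\Q[z,Y]$ of total degree at most
$D$.
\label{claim:zero}
\end{claim}

Suppose that $\Q(\zeta,F(\zeta))$ has transcendence degree at most
$k-1$. Let $g$ be a large denominator of a convergent of $\theta$, and
put
\[ M:=\lceil g^{2/3}\rceil,\qquad h:=\lceil g^{3/4}\rceil,\qquad
N:=8gM,\qquad D:=\sigma rM, \]
where $r$ is the step associated with $N$. All of these numbers are at
most $g^{O(1)}$.

There are $(D+1)\binom{M+k}{k}$ monomials $z^nX^{\bj}$ with $n\le D$ and
$|\bj|\le M$. Some arc of length $1/(4g)$ therefore contains the phases
of a set $\mathcal M$ of them with $|\mathcal M|\gg DM^k/g$. Let $E$ be
any combination of the monomials in $\mathcal M$ with integer
coefficients of absolute value at most $2^h$. Then $E^*\in\Z[z,Y]$,
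$\deg_zE^*\le2D$, and $\deg_YE^*\le M$. Moreover $|\mathcal M|$ and the
$L(QY_i-R_i)$ are at most $g^{O(1)}$, and $M\log g=o(h)$, so for large
$g$ we have
\begin{equation}
L(E^*)\le2^hg^{O(M)}\le e^h.
\label{eq:length}
\end{equation}
By Proposition~\ref{prop:count}, there are at most
$\exp(O(DhM^{k-2}))$ possible values of $E^*(\zeta,F(\zeta))$. The
number of $E$ with coefficients in $\{0,\ldots,2^h-1\}$ is
$2^{h|\mathcal M|}$. This is larger when $g$ is large, because
$h|\mathcal M|\gg DhM^k/g$ and $M^2/g\to\infty$. Subtracting two
polynomials that give the same value, we obtain a non-zero $E$ of width
at most $1/(4g)$ that satisfies~\eqref{eq:length} and for which the
series
\[ \sum_{n=0}^\infty v_nz^n:=E(z,G)=E^*(z,F)\in\Z[[z]] \]
vanishes at $\zeta$.

By Claim~\ref{claim:zero}, this series has finite order $T\le g^{O(1)}$.
By~\eqref{eq:width}, any $m,m'$ in its support satisfy
$\|(m-m')\theta\|\le1/(2g)$. So $v_{T+l}=0$ for $0<l<g$,
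by~\eqref{eq:CF}. In a product of at most $M$ of the series $F_i$, the
coefficient of $z^n$ has absolute value at most $(n+2)^{(c_1+1)M}$. For
$l\ge g$ we have $T+l+2\le l^{O(1)}$, $M\ll l^{2/3}$, and
$h\ll l^{3/4}$, whence
\[ |v_{T+l}|\le e^h(T+l+2)^{(c_1+1)M}\le\exp(c_3l^{3/4}) \]
with $c_3$ independent of $g$ and $l$. Since $v_T$ is a non-zero
integer and the series vanishes at $\zeta\neq0$,
\[ 1\le|v_T|=\Bigl|\sum_{l\ge g}v_{T+l}\zeta^l\Bigr|
\le\sum_{l\ge g}\exp(c_3l^{3/4})\,|\zeta|^l . \]
The right-hand side tends to $0$ as $g\to\infty$, which is a
contradiction.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:zero}]
We show by induction on $s\le k$ that $T:=\ord P(z,F)$ is at most
$D^{O(1)}$ for non-zero $P\in\Q[z,Y_1,\ldots,Y_s]$ of total degree at
most $D$. This is clear for $s=0$. Let $s\ge1$; from here on $X$ and $Y$
consist of $s$ variables each. The order is additive and $P$ has at most
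$D$ irreducible factors, so we may assume that $P$ is irreducible and
involves $Y_s$. Put $M:=\deg_YP$, so that $1\le M\le D$. The plan is to
find a second polynomial, not divisible by $P$, that also gives a series
of order at least $T$, and then to eliminate $Y_s$.

Put $g:=D^C+2D+2$ and $K:=2(D+1)^s$. Since $\theta$ is not a Liouville
number, there is a positive integer $J\le D^{O(1)}$ such that
\begin{equation}
\|n\theta\|>2/J\qquad\text{for }0<n<g.
\label{eq:J}
\end{equation}
We use the notation $r,Q,R,G,E^*$ from the start of the preceding proof,
now with $N:=gDKJ$. Then $g\le r\le D^{O(1)}$ and $2M/N<1/(KJ)$.

\emph{Step 1: a second polynomial.}
The polynomial $\widetilde P(z,X):=Q^MP(z,(R+X)/Q)$ satisfies
$\widetilde P^*=Q^MP$ and has degree at most $D_0:=D+\sigma rD$ in $z$.
Cut $\R/\Z$ into $KJ$ half-open arcs of equal length and colour them
cyclically with $K$ colours. The number of monomials $z^nX^{\bj}$ with
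$n\le2D_0$ and $|\bj|\le M$ is less than $K(D_0+1)$. So for some colour,
say red, at most $D_0$ of them have a red phase. Solving at most $D_0$
homogeneous linear equations in $D_0+1$ unknowns, we find a non-zero
$S\in\Q[z]$ of degree at most $D_0$ such that no monomial of
$S\widetilde P$ has a red phase.

The complement of the red arcs consists of $J$ arcs, each of length less
than $1/J$, at distance at least $1/(KJ)$ from one another. Group the
monomials by these arcs to write $S\widetilde P=E_1+\cdots+E_J$. Since
$2M/N<1/(KJ)$, it follows from~\eqref{eq:phase} that the series
$E_l(z,G)$ have pairwise disjoint supports. Their sum is $SQ^MP(z,F)$,
so each of them has order at least $T$. Let $E$ be one of the
polynomials $E_l$ that is non-zero. Then $E$ has width at most $1/J$,
and $E^*$ is a non-zero polynomial of total degree at most $D^{O(1)}$
with
\[ \deg_YE^*\le M\qquad\text{and}\qquad\ord E^*(z,F)\ge T. \]

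\emph{Step 2: $P$ does not divide $E^*$.}
Suppose that it does. Comparing degrees in $Y$, we get $E^*=S_1P$ with
$S_1\in\Q[z]$ non-zero. Choose $\bj$ and $i$ such that $|\bj|=M-1$ and
$Y_iY^{\bj}$ has a non-zero coefficient in $P$. Then
\[ \partial_Y^{\bj}P=A_0+A_1Y_1+\cdots+A_sY_s, \]
where the $A_l\in\Q[z]$ have degree at most $D$ and $A_i\ne0$. Put
\[ \Lambda:=A_0+\sum_{l=1}^sA_lF_l,\qquad
U:=(\partial_X^{\bj}E)(z,G),\qquad
V:=(\partial_{X_i}\partial_X^{\bj}E)(z,G). \]
Differentiating the identity $E(z,QY-R)=S_1P$ and substituting $Y=F$
gives $Q^{M-1}U=S_1\Lambda$ and $Q^MV=S_1A_i$. Hence $V\ne0$ and
\[ \Lambda=A_i\,\frac{U}{QV}. \]
Differentiation in $X$ shifts the phases of all surviving monomials by
the same amount, so it does not increase width. By~\eqref{eq:width}
and~\eqref{eq:J}, distinct elements of the support of $U$ differ by at
least $g$. The same holds for $V$, and also for $Q$, since $r\ge g$. The
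Short-Runs Property shows that $\Lambda\neq0$. Consequently
\[ \Lambda=\kappa z^mA_i(z)\,(1+z^gW(z)) \]
for some $\kappa\in\Q\setminus\{0\}$, $m\in\Z$, and $W\in\Q[[z]]$. Here
$m\ge-D$, since $\Lambda$ is a power series. Thus the support of
$\Lambda$ misses $[m+D+1,m+g-1]$. With $n:=m+2D+1>D$, the support of
$\Lambda-A_0=\sum_{l\ge1}A_lF_l$ therefore misses
$[n,m+g-1]=[n,n+D^C]$. This contradicts the Short-Runs Property.

\emph{Step 3: elimination.}
As $P$ is irreducible, involves $Y_s$, and does not divide $E^*$, the
resultant $P_0$ of $P$ and $E^*$ with respect to $Y_s$ is a non-zero
element of $\Q[z,Y_1,\ldots,Y_{s-1}]$. (If $E^*$ does not involve $Y_s$,
it is a positive power of $E^*$.) It has total degree at most $D^{O(1)}$
and lies in the ideal generated by $P$ and $E^*$. By the induction
hypothesis, $T\le\ord P_0(z,F)\le D^{O(1)}$.
\end{proof}

Our second condition concerns the opposite situation, in which the
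defect vanishes on very long intervals. For $\lambda,w\in\mathbb C^k$ we
write $\lambda\cdot w:=\sum_i\lambda_iw_i$ and $|w|:=\max_i|w_i|$.

\begin{definition}
The sequence $\bu$ satisfies \emph{Condition} (B) if there are a
positive integer $\sigma$ and a sequence of triples $(r,D,T)$ of
positive integers, with $r\to\infty$, $D\ge\sigma r$, and $T\ge D^2$,
such that the defects with step $r$ have the following properties.
\begin{enumerate}
\item \emph{Isolated Defect}: $w_n=0$ whenever $D\le n<T+r$ and
$n\ne T$.
\item \emph{Regular Growth}: for every non-zero $\lambda\in\mathbb C^k$
there is a $d\ge0$ such that, for all but finitely many of the triples,
$|\lambda\cdot w_T|\gg T^d$ and $|\lambda\cdot w_n|\ll n^d$ for all
$n\ge T$. The implied constants may depend on $\lambda$ but not on the
triple.
\end{enumerate}
\label{def:B}
\end{definition}

\begin{theorem}
If $\bu$ satisfies Condition (B), then
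$\trdeg_\Q\Q(\zeta,F_1(\zeta),\ldots,F_k(\zeta))\ge k$ for every
$\zeta\in\mathbb C$ with $0<|\zeta|<1$.
\label{thm:B}
\end{theorem}
\begin{proof}
Suppose that the bound fails at $\zeta$, and choose a transcendence
basis among the $k+1$ coordinates of $\omega:=(\zeta,F(\zeta))$. At
least two coordinates are left over. Take the minimal polynomials of two
of them over the field generated by the basis, and clear denominators.
This gives $P_1,P_2\in\Z[z,Y]$ that vanish at $\omega$. Each involves
just one of the two chosen variables, and its partial derivative in that
variable is non-zero at $\omega$. So the gradients $\nabla P_1(\omega)$
and $\nabla P_2(\omega)$ are linearly independent. Put
$\phi_j(z):=P_j(z,F(z))$.

We may assume that $\phi_1$ and $\phi_2$ are not both identically zero.
Indeed, if $\phi_1$ is identically zero, then removing all factors
$2z-1$ from $P_1$ and setting $z=1/2$ shows that
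$F_1(1/2),\ldots,F_k(1/2)$ are algebraically dependent. The bound then
fails at $1/2$ as well, and we can start again with $\zeta=1/2$ and
$P_1=2z-1$. After exchanging $P_1$ and $P_2$ if necessary, $\phi_1$ has
a zero of finite order $\nu\ge1$ at $\zeta$, and $\mu:=\phi_2/\phi_1$ is
holomorphic on a closed disc $\Omega$ centred at $\zeta$. We take
$\Omega$ inside $\{0<|z|\le\rho\}$ for some $\rho<1$.

The function
\[ \Theta(z,Y):=P_2(z,Y)-\mu(z)P_1(z,Y) \]
satisfies $\Theta(z,F(z))=0$ on $\Omega$. Its gradient at $\omega$ is
$\nabla P_2(\omega)-\mu(\zeta)\nabla P_1(\omega)$, which is non-zero and
annihilates the vector $(1,F'(\zeta))$. It follows that the gradient in
the variables $Y$ alone is non-zero:
\[ \lambda:=\nabla_Y\Theta(\omega)\ne0 . \]

Now take a triple $(r,D,T)$ with $r$ large. Put $Q:=(1-z^r)^\sigma$ and
write $QF=R+G$, where this time $R$ comprises the terms of degree less
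than $D$. By the Isolated-Defect Property, $G=\sum_{n\ge T}w_nz^n$. Put
$\widetilde F:=R/Q$. We have $|w_n|\ll n^{c_1}$, and $1\ll|Q|\ll1$ on
$\Omega$, so
\begin{equation}
|F(z)-\widetilde F(z)|=|G(z)/Q(z)|\ll T^{c_1}|z|^T\ll\rho^{T/2}
\qquad(z\in\Omega).
\label{eq:tail}
\end{equation}
Put $\eta:=\rho^{T/(4\nu)}$. On the circle $|z-\zeta|=\eta$ we have
$|\phi_1(z)|\gg\rho^{T/4}$, whereas
$|P_1(z,\widetilde F(z))-\phi_1(z)|\ll\rho^{T/2}$. By Rouch\'e's theorem,
$P_1(z,\widetilde F(z))$ is not identically zero and has a zero $\gamma$
with $|\gamma-\zeta|<\eta$. The points $(\gamma,F(\gamma))$ and
$(\gamma,\widetilde F(\gamma))$ are both within $O(\eta)$ of $\omega$.
In particular, $|P_2(\gamma,\widetilde F(\gamma))|\ll\eta$.

Let $s$ be the larger of the total degrees of $P_1$ and $P_2$. The
polynomials $Q^sP_j(z,\widetilde F)\in\Z[z]$ have degree $O(D)$ and
length $D^{O(1)}$. By Proposition~\ref{prop:liouville}, the number
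$P_2(\gamma,\widetilde F(\gamma))$ is either zero or of absolute value
at least $\exp(-O(D\log D))$. Since $T\ge D^2$ and $D\to\infty$, it is
zero for large $r$.

Thus $\Theta(\gamma,\cdot)$ vanishes at $\widetilde F(\gamma)$ as well
as at $F(\gamma)$. On the segment joining these points its gradient is
$\lambda+O(\eta)$. Integrating along the segment gives
$|\lambda\cdot(F(\gamma)-\widetilde F(\gamma))|\ll
\eta\,|F(\gamma)-\widetilde F(\gamma)|$, and so, by~\eqref{eq:tail},
\begin{equation}
|\gamma^{-T}\lambda\cdot G(\gamma)|\ll\eta\,T^{c_1}.
\label{eq:small}
\end{equation}
On the other hand, $\lambda$ does not depend on the triple, so the two
properties in Definition~\ref{def:B} give
\[ \gamma^{-T}\lambda\cdot G(\gamma)
=\lambda\cdot w_T+O\Bigl(T^d\sum_{l\ge r}(1+l)^d\rho^l\Bigr)
=\lambda\cdot w_T+o(T^d), \]
which has absolute value $\gg T^d\ge1$. This
contradicts~\eqref{eq:small}, because $\eta\,T^{c_1}\to0$.
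\end{proof}

\section{Hecke-Mahler Series}
\label{sec:HM}

We now apply the two conditions to sequences that are somewhat more
general than those in~\eqref{eq:HM}. Let $\theta$ be an irrational real
number, let $\alpha_1,\ldots,\alpha_k\in\R$ and
$f_1,\ldots,f_k\in\Z[x,y]$, and define $\bu$ by
\begin{equation}
u_{n,i}:=f_i(n,\lfloor n\theta+\alpha_i\rfloor).
\label{eq:u}
\end{equation}
This sequence has polynomial growth, as required in
Section~\ref{sec:conditions}. Fix an integer $\sigma$ greater than the
total degree of every $f_i$. A $\sigma$-th difference annihilates
polynomials of degree less than $\sigma$, so every complex linear
combination $f$ of the $f_i$ satisfies
\begin{equation}
\sum_{l=0}^\sigma b_l\,f(n-lr,m-lp)=0\qquad(n,m,r,p\in\Z).
\label{eq:diff}
\end{equation}

\begin{theorem}
Assume that $\theta$ is not a Liouville number and that
\begin{enumerate}
\item there is a $c>0$ such that
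$\|n\theta+\alpha_i-\alpha_j\|\ge(|n|+2)^{-c}$ for all $n\in\Z$ whenever
$\alpha_i\ne\alpha_j$;
\item for each $\alpha\in\R$, the polynomials $\partial_yf_i$ with
$\alpha_i=\alpha$ are linearly independent over $\Q$.
\end{enumerate}
Then the sequence~\eqref{eq:u} satisfies Condition (A).
\label{thm:dioph}
\end{theorem}
\begin{proof}
Let $N\ge2$. Choose a convergent $p/r$ of $\theta$ with
$\sigma N\le r\le N^{O(1)}$, so that $\sigma|r\theta-p|<1/N$. If
$\|n\theta+\alpha_i\|>1/N$, then
$\lfloor(n-lr)\theta+\alpha_i\rfloor=\lfloor n\theta+\alpha_i\rfloor-lp$
for $0\le l\le\sigma$, and so $w_{n,i}=0$ by~\eqref{eq:diff}. This
computation, which comes from~\cite{LOW24}, proves the Thin-Defect
Property.

For the Short-Runs Property, let $A_i=\sum_{l=0}^NA_{i,l}z^l\in\Q[z]$ be
not all zero. For $t\in\R$ define the polynomial
\[ H_t(x,y):=\sum_{i=1}^k\sum_{l=0}^NA_{i,l}\,
f_i\bigl(x-l,\ y+\lfloor t-l\theta+\alpha_i\rfloor\bigr), \]
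which has total degree less than $\sigma$. For all integers $n\ge N$ and
$m$, the coefficient of $z^n$ in $\sum_iA_iF_i$ equals
$H_{n\theta-m}(n,m)$.

Choose $i_0,l_0$ with $A_{i_0,l_0}\ne0$ and put
$t_0:=l_0\theta-\alpha_{i_0}$. By Assumption~1 and the assumption on
$\theta$, there is an $\varepsilon$ with $N^{-O(1)}\le\varepsilon<1$
such that $\|t_0-l\theta+\alpha_i\|\ge\varepsilon$ for all $i$ and all
$l\in\{0,\ldots,N\}$, except when $l=l_0$ and $\alpha_i=\alpha_{i_0}$.
Hence $H_t$ is independent of $t$ on each of the intervals
$(t_0-\varepsilon,t_0)$ and $(t_0,t_0+\varepsilon)$, and the two
resulting polynomials differ by
\[ f(x-l_0,y)-f(x-l_0,y-1),\qquad\text{where }
f:=\sum_{i\,:\,\alpha_i=\alpha_{i_0}}A_{i,l_0}f_i . \]
By Assumption~2 we have $\partial_yf\ne0$, so this difference is
non-zero. There are therefore a real $t_1$ and a non-zero polynomial $H$
such that $H_t=H$ whenever $|t-t_1|<\varepsilon/2$.

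Take consecutive convergents $p/q$ and $p'/q'$ with
$8\sigma/\varepsilon\le q<q'\le N^{O(1)}$, and let $n_0\ge N$. For
$0\le j<q$ the number $j\theta$ is within $1/q$ of $jp/q$, and modulo
$1$ these fractions run through all multiples of $1/q$. So there are
integers $n_1\in[n_0,n_0+q)$ and $m_1$ with
$|n_1\theta-m_1-t_1|\le2/q$. All the points
\[ (n,m)=(n_1,m_1)+j(q,p)+j'(q',p'),\qquad j,j'\in\{0,\ldots,\sigma-1\}, \]
then satisfy $|n\theta-m-t_1|\le2\sigma/q<\varepsilon/2$. The vectors
$(q,p)$ and $(q',p')$ are linearly independent, so $H(n,m)$ is a
non-zero polynomial in $(j,j')$ of degree less than $\sigma$. It cannot
vanish on all of $\{0,\ldots,\sigma-1\}^2$. Hence the support of
$\sum_iA_iF_i$ meets $[n_0,n_0+2\sigma q']$, and
$2\sigma q'\le N^{O(1)}$.
\end{proof}

\begin{theorem}
Assume that $\theta$ is a Liouville number, that
$\alpha_1=\cdots=\alpha_k=\alpha$, and that the polynomials
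$\partial_yf_1,\ldots,\partial_yf_k$ are non-zero and have distinct total
degrees. Then the sequence~\eqref{eq:u} satisfies Condition (B).
\label{thm:liou}
\end{theorem}
\begin{proof}
There are infinitely many pairs of consecutive convergents $p/r$ and
$p'/r'$ of $\theta$ with $r'\ge r^5$. We construct a triple $(r,D,T)$
from each such pair with $r$ large. Put $\delta:=r\theta-p$, and for
$n\in\Z$ put
\[ a_n:=\lfloor n\theta+\alpha\rfloor,\qquad
\varepsilon_n:=a_n-a_{n-r}-p
=\lfloor n\theta+\alpha\rfloor-\lfloor n\theta+\alpha-\delta\rfloor
\in\{0,\pm1\}. \]
Then
\begin{equation}
a_{n-lr}=a_n-lp-\sum_{j=0}^{l-1}\varepsilon_{n-jr}\qquad(0\le l\le\sigma).
\label{eq:jumps}
\end{equation}
Call $n$ a \emph{jump} if $\varepsilon_n\ne0$. This happens exactly when
$n\theta$ lies in a certain half-open arc of length $|\delta|$. So there
are infinitely many positive jumps, and by~\eqref{eq:CF} distinct jumps
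differ by at least $r'$.

Put $B_1:=\sigma r$ and $B_2:=4B_1^2$. For large $r$ the disjoint
intervals $[B_1,4B_1^2)$ and $[B_2,4B_2^2)$ both lie in $[0,r')$, so one
of them, say $[B,4B^2)$, contains no jump. Let $D:=2B$ and let $T$ be
the least jump with $T\ge B$. Then $D\ge\sigma r$ and $T\ge D^2$, and
$T$ is the only jump in $[B,T+r)$.

By~\eqref{eq:diff} and~\eqref{eq:jumps}, we have $w_n=0$ unless one of
$n,n-r,\ldots,n-(\sigma-1)r$ is a jump. If $D\le n<T+r$, then all these
numbers lie in $[B,T+r)$, and one of them equals $T$ only if $n=T$. This
proves the Isolated-Defect Property.

For the Regular-Growth Property, let $\lambda\in\mathbb C^k$ be
non-zero, put $f:=\sum_i\lambda_if_i$, and let $d$ be the total degree
of $\partial_yf$. Since the $\partial_yf_i$ have distinct degrees, the
homogeneous part of $\partial_yf$ of degree $d$ is a non-zero multiple
of a non-zero form with integer coefficients. Its value $\kappa$ at
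$(1,\theta)$ is non-zero, because $\theta$ is transcendental.
By~\eqref{eq:diff}, for $n\ge T$ we have
\[ \lambda\cdot w_n=\sum_{l=0}^\sigma
b_l\bigl(f(n-lr,a_{n-lr})-f(n-lr,a_n-lp)\bigr). \]
In each term the two second arguments differ by at most $\sigma$,
by~\eqref{eq:jumps}, and all arguments are $O(n)$. Hence
$|\lambda\cdot w_n|\ll n^d$. For $n=T$, formula~\eqref{eq:jumps} reads
$a_{T-lr}=a_T-\varepsilon_T-lp$ for $1\le l\le\sigma$.
Applying~\eqref{eq:diff} with $m=a_T-\varepsilon_T$, and using
$a_T=\theta T+O(1)$, we obtain
\[ \lambda\cdot w_T=f(T,a_T)-f(T,a_T-\varepsilon_T)
=\varepsilon_T\,\kappa\,T^d+O(T^{d-1}). \]
As $\varepsilon_T=\pm1$, this gives $|\lambda\cdot w_T|\gg T^d$ for
large $r$.
\end{proof}

Between them, the last two theorems cover every irrational slope, and we
arrive at the main result.

\begin{theorem}
Let $\theta$ be an irrational real number and $\beta$ a complex number
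with $|\beta|>1$. The numbers
$\xi_i:=\sum_{n=0}^\infty f_i(n,\lfloor n\theta+\alpha_i\rfloor)\beta^{-n}$
satisfy
\[ \trdeg_\Q\Q(\beta,\xi_1,\ldots,\xi_k)\ge k \]
in each of the following cases:
\begin{enumerate}
\item[(i)] the real numbers $\alpha_i$ are all equal, the $f_i$ lie in
$\overline{\Q}[y]$, and $1,f_1,\ldots,f_k$ are linearly independent over
$\overline{\Q}$;
\item[(ii)] the real numbers $\alpha_i$ are all equal, the $f_i$ lie in
$\Z[x,y]$, and the $\partial_yf_i$ are non-zero and have distinct total
degrees;
\item[(iii)] the $f_i$ lie in $\Z[x,y]$ and the assumptions of
Theorem~\ref{thm:dioph} hold.
\end{enumerate}
\label{thm:main}
\end{theorem}
\begin{proof}
Put $\zeta:=\beta^{-1}$. Case~(iii) follows from
Theorems~\ref{thm:A} and~\ref{thm:dioph}. If $\theta$ is not a Liouville
number then Case~(ii) is contained in Case~(iii), and otherwise it
follows from Theorems~\ref{thm:B} and~\ref{thm:liou}.

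In Case~(i), let $m$ be the largest degree of the $f_i$ and extend
$1,f_1,\ldots,f_k$ to a basis $1,f_1,\ldots,f_m$ of the polynomials in
$\overline{\Q}[y]$ of degree at most $m$. In the notation
of~\eqref{eq:HM} we have $\xi(1)\in\Q(\beta)$, and so
\[ \overline{\Q}\bigl(\beta,\xi(f_1),\ldots,\xi(f_m)\bigr)
=\overline{\Q}\bigl(\beta,\xi(y),\ldots,\xi(y^m)\bigr). \]
By Case~(ii) this field has transcendence degree at least $m$. Omitting
$m-k$ generators lowers the transcendence degree by at most $m-k$.
\end{proof}

Case~(i) is the inequality~\eqref{eq:main}. Equality holds whenever
$\beta$ or $\xi_1$ is algebraic. Since $\xi_1$ is a non-constant
holomorphic function of $\beta$, the open mapping theorem shows that it
is algebraic for a dense set of bases. All these bases are
transcendental, by the case $k=1$. Taking $f_i:=x^{i-1}f(y)$ in
Case~(ii) says much more about them.

\begin{corollary}
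Let $\theta,\alpha\in\R$ with $\theta$ irrational, let $f\in\Z[y]$ be
non-constant, and put
$F(z):=\sum_{n=0}^\infty f(\lfloor n\theta+\alpha\rfloor)z^n$. If
$0<|\zeta|<1$ and $F(\zeta)$ is algebraic, then
$\zeta,F'(\zeta),F''(\zeta),\ldots$ are algebraically independent. In
particular, for algebraic $a$, every zero of $F-a$ in the punctured unit
disc is simple.
\end{corollary}
\begin{proof}
The weights $x^{i-1}f(y)$, $1\le i\le k$, give the series
$(z\frac{d}{dz})^{i-1}F$. Their values at $\zeta$ generate the same field
over $\Q(\zeta)$ as $F(\zeta),\ldots,F^{(k-1)}(\zeta)$. By
Theorem~\ref{thm:main}(ii) this field has transcendence degree at least
$k$ over $\Q$. As $F(\zeta)$ is algebraic, the $k$ numbers
$\zeta,F'(\zeta),\ldots,F^{(k-1)}(\zeta)$ are algebraically independent.
\end{proof}

By Liouville's inequality, the Diophantine assumptions in Case~(iii)
hold when $\theta$ and the $\alpha_i$ are algebraic and distinct
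$\alpha_i$ are incongruent modulo $\Z+\Z\theta$. We do not know whether
incongruence alone suffices for arbitrary irrational $\theta$ and real
$\alpha_i$. We also leave open the analogue of Schanuel's conjecture for
these series, in which several complex bases are considered at once.

\end{document}
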